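# One Signed Histogram Is Sample-Optimal for Every Additive Functional of Discrete Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of $\theta(P;\phi)=\sum_{i=1}^k\phi(p_i)$ from samples of one or several distributions on $k$ symbols. We construct a single estimator, a signed measure $\hat\mu$ that does not depend on $\phi$. For every bounded $\phi$, every $k\ge3$ and every $n$, the estimate $\int\phi\,d\hat\mu$ computed from $Cn$ samples has risk at most $C$ times the minimax risk for $n$ samples. The constant $C$ depends only on the number of distributions. We also give an explicit formula for the minimax risk, up to such constants, in terms of local best polynomial approximation of $\phi$. Both the signs and the extra samples are necessary. Nonnegative measures lose a factor $\ln k$ in sample size, which proves a conjecture of Han. Without extra samples, every signed measure loses a factor $(\ln\ln k)^2$ in risk.

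## 1 Introduction

Consider $D\ge1$ unknown distributions on an alphabet of size $k$. Let $p_i\in[0,1]^D$ list the probabilities that they give to symbol $i$. Then $P=(p_1,\dots,p_k)$ belongs to the set $\mathcal M_k$ of tuples with $\sum_ip_i=\mathbf 1=(1,\dots,1)$. A bounded function $\phi:[0,1]^D\to\mathbb R$ defines the *additive functional*
$$\theta(P;\phi)=\sum_{i=1}^k\phi(p_i).$$
The case $D=1$ contains Shannon entropy, power sums and distance to uniformity. The case $D=2$ contains total variation, squared Hellinger distance and every other bounded $f$-divergence. Given $n$ independent samples from each distribution, the minimax risk is
$$R^*(n,k;\phi)=\inf_{\hat\theta}\sup_{P\in\mathcal M_k}\mathbb E\big(\hat\theta-\theta(P;\phi)\big)^2 .$$

Fukuchi and Sakuma [1–3] asked which property of $\phi$ determines $R^*$, and how to build an optimal estimator for a general $\phi$. They treated $D=1$ and functions whose derivatives diverge at the origin like those of $p^\alpha$.

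A second question is whether one estimator can serve all $\phi$. Since $\theta(P;\phi)$ is the integral of $\phi$ against the histogram $\sum_i\delta_{p_i}$, one would like to estimate this measure once and then integrate any $\phi$ against the estimate. We answer both questions for all bounded $\phi$.

### 1.1 Related Work

Polynomial approximation and moment matching entered functional estimation through [4, 5]. Jiao, Venkat, Han and Weissman [6] and Wu and Yang [7] used them to find the minimax rate for entropy, and [6] also treats power sums. The papers [1–3] extend these rates to classes defined by a divergence speed. Particular divergences are treated in [8, 9]. Our estimator has the two-stage form of [6, 7], and our lower bound uses their two-prior method.

For general $\phi$, Valiant and Valiant [10] showed that estimators obtained from a linear program are nearly optimal, under a continuity assumption and at moderate accuracy. Polyanskiy and Wu [11] related the risk of separable functionals to a convex program over pairs of priors. These descriptions are variational, and the estimator must be recomputed for each $\phi$. Hao and Orlitsky [12] used piecewise polynomials to attain the worst-case rate over the Lipschitz class.

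Estimators that do not depend on $\phi$ include profile maximum likelihood [13–15] and local moment matching [16]. For broad classes of functionals they are sample-optimal when the target error is well above $n^{-1/3}$. Acharya et al. [13] conjectured optimality at every accuracy. Han [17] disproved this. He showed that below $n^{-1/3}$ no estimated distribution is optimal for all Lipschitz $\phi$, provided that it is also accurate in sorted $\ell_1$ distance. He conjectured that this proviso can be removed.

### 1.2 Our Contribution

We show that optimality for all $\phi$ at all accuracies is possible once the estimated histogram may have negative weights. Table 1 summarizes the results.

| Estimated histogram | Samples | Largest ratio of its risk to $R^*(n,k;\phi)$ over $\phi$ | |
|---|---|---|---|
| signed, explicit | $Cn$ | $\lesssim1$ for all $n$ and $k\ge3$ | Theorem 2 |
| any nonnegative one of mass $k$ | $An$, $A\ge1$ | $\gtrsim(\ln k)/A$ for $n\ge k^3$ | Theorem 3 |
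| any signed one | $n$ | $\gtrsim(\ln\ln k)^2$ for $n\ge n_0(k)$ | Theorem 4 |

*Table 1: Summary of results.*

The positive result rests on Theorem 1, which identifies the property of $\phi$ sought in [1–3]. It is a weighted maximum of local polynomial approximation errors, taken over all locations and all degrees up to a logarithmic cutoff. One linear interpolation operator yields both the estimator and the least favorable priors. This is why the bounds match without any regularity of $\phi$.

**Notations.** Throughout, $k\ge3$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $D$, and $a\asymp b$ if this holds in both directions. The letter $C$ denotes such constants. We put $a\wedge b=\min\{a,b\}$ and $|x|=\sum_a|x_a|$, and $\|x\|$ is the Euclidean norm. The degree of a polynomial is its largest degree in a single variable, unless we say total degree.

## 2 Preliminaries

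### 2.1 Windows and Weights

For $x,y\in[0,1]^D$ let
$$\angle(x,y)=\max_a\big|\arcsin\sqrt{x_a}-\arcsin\sqrt{y_a}\big|,\qquad Z(x,y)=\sqrt n\,\angle(x,y).$$
Thus $Z$ measures distance in units of sampling noise. The *window* of order $d$ at $x$ is the box $I_d(x)=\{y:Z(x,y)^2\le d\}$. Define
$$v(x)=\frac1k+|x|,\qquad K(x)=\min\Big\{k,\;n,\;\frac1{\max_ax_a}\Big\},\qquad L(x)=1+\Big\lfloor\tfrac12\ln K(x)\Big\rfloor .$$
Roughly, $K(x)$ is the number of observed symbols that can have probabilities near $x$. Note that $\sum_iv(p_i)=1+D$, that $L(x)\le n$, and that $\sqrt{K(x)}\le e^{L(x)}\le e\sqrt{K(x)}$.

Put $\sigma(t)=\sqrt{t(1-t)}$ and $\angle=\angle(x,y)$. The substitution $t=\sin^2\alpha$ gives
$$|\sqrt{x_a}-\sqrt{y_a}|\le\angle,\qquad|\sigma(x_a)-\sigma(y_a)|\le\angle,\qquad|x_a-y_a|\le2\angle\,(\sigma(x_a)+\angle).\tag{1}$$
It also shows that, for $d\le n$, side $a$ of $I_d(x)$ has length $\gtrsim\sqrt{d/n}\,(\sigma(x_a)+\sqrt{d/n})$. From (1) and the definitions,
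$$K(y)\le(1+Z(x,y))^2K(x),\qquad v(x)\lesssim\frac1{K(x)},\qquad\frac{1\wedge n|x|}{K(x)}\lesssim v(x),\tag{2}$$
and
$$n\|x-y\|^2\lesssim(v(x)+v(y))\,Z(x,y)^2.\tag{3}$$

### 2.2 Best Polynomial Approximation

The weighted error of best approximation on a window is
$$E_d(\phi;x)=\inf_{\deg g<d}\ \sup_{y\in I_d(x)}\frac{|\phi(y)-g(y)|}{v(y)} .$$

### 2.3 Localized Interpolation

Best approximation is not linear in $\phi$, so we use an interpolation operator of de la Vallée Poussin type. For an integer $m\ge1$ let
$$\mathcal D_m(t)=\frac{\sin((2m+1)t/2)}{(2m+1)\sin(t/2)},\qquad\ell(t)=\mathcal D_{6m}(t)\,\mathcal D_m(t)^5,\qquad t_j=\frac{2\pi j}{12m+1}.$$
Parametrize an interval $[a,b]$ by $y(t)=a+(b-a)\sin^2(t/2)$. Define nodes $z_j=y(t_j)$ for $0\le j\le6m$, and functions
$$\ell_0(y(t))=\ell(t),\qquad\ell_j(y(t))=\ell(t-t_j)+\ell(t+t_j)\quad(j\ge1).$$
These are even trigonometric polynomials in $t$, hence polynomials in $y$ of degree at most $11m$. On a box $I$, take products of the nodes and of the polynomials, and set $T_{I,m}\phi=\sum_j\phi(z_j)\ell_j$.

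**Lemma 1.** *The operator $T_{I,m}$ fixes all polynomials of degree at most $m$. If $I=I_d(x)$ and $m\ge d/22$, then for all $y\in I$,*
$$\sum_j|\ell_j(y)|\,\big(v(z_j)+v(y)\big)\big(1+d\,Z(z_j,y)^2\big)\lesssim v(y).\tag{4}$$

### 2.4 Sums over Symbols

The next lemma lets us analyze the estimator with a fixed number of samples.

**Lemma 2.** *Let $X_1,X_2,\dots$ be finitely many independent random symbols. Let $U_i$ be a function of the indicators $(1\{X_t=i\})_t$. Then $\operatorname{Var}(\sum_iU_i)\le2\sum_i\operatorname{Var}U_i$.*

All lemmas are proved in the appendices.

## 3 Main Results

**Definition 1.** The *approximation index* of $\phi$ is
$$\rho(n,k;\phi)=\inf_{c\in\mathbb R^D}\ \sup_{x\in[0,1]^D}\ \max_{1\le d\le L(x)}\ \frac{e^d}{\sqrt{K(x)}}\,E_d\big(\phi-\langle c,\cdot\rangle;x\big).$$

The infimum affects only the terms with $d=1$. It reflects the fact that a linear $\phi$ has a constant $\theta$.

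**Theorem 1.** *There are positive integers $C_0,C_1,C_2$, depending only on $D$, such that for all $n\ge1$, $k\ge3$ and bounded $\phi$,*
$$R^*(C_2n,k;\phi)\le C_0\,\rho(n,k;\phi)^2,\qquad\rho(C_1n,k;\phi)^2\le C_0\,R^*(n,k;\phi).$$

Thus $\rho$ determines the sample complexity of every additive functional, up to constant factors in the sample size and the accuracy. If $\rho$ changes by a bounded factor when $n$ is multiplied by a constant, then $R^*\asymp\rho^2$. The condition $k\ge3$ is needed: for $k=2$, any $\phi$ with $\phi(\mathbf 1-x)=-\phi(x)$ gives $\theta=0$.

**Theorem 2.** *For all $n\ge1$ and $k\ge3$ there is an explicit, finitely supported signed measure $\hat\mu$, computed from $C_1C_2n$ samples of each distribution, such that for every bounded $\phi$,*
$$\sup_{P\in\mathcal M_k}\mathbb E\Big(\int\phi\,d\hat\mu-\theta(P;\phi)\Big)^2\le C_0^2\,R^*(n,k;\phi).$$

The benchmark on the right is the best estimator designed for that particular $\phi$. So any risk bound for any additive functional, obtained by any method, also holds for $\hat\mu$ up to constants.

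**Remark 1.** The terms with $d=1$ measure local oscillation and correspond to variance. The terms with $d=L(x)$ correspond to irreducible bias. For example, take $D=1$, $\phi(p)=p^\alpha$ with non-integer $\alpha>0$, and $k\ln k\le n$. The error of degree-$d$ approximation of $p^\alpha$ on $[0,1]$ has order $d^{-2\alpha}$ [18]. Hence the term at $x=0$, $d=L(0)$ has order $k/(n\ln k)^\alpha$. In particular, the rate $k^2/(n\ln n)^{2\alpha}$ stated in [2, 3] for small $\alpha$ cannot hold when $k$ is polylogarithmic in $n$.

Two consequences illustrate the formula. Part (i) for $D=1$ is the rate of [12]. Part (ii) covers every bounded $f$-divergence with $f$ not affine.

**Corollary 1.**

*(i) If $\phi$ is 1-Lipschitz and $n\ge3$, then $\rho(n,k;\phi)^2\lesssim k/(n\ln(k\wedge n))$.*

*(ii) Let $\phi$ be continuous, positively homogeneous of degree one, and not linear. For every sufficiently small fixed $\varepsilon>0$, the least $n$ with $R^*(n,k;\phi)\le\varepsilon^2$ has order $k/\ln k$ as $k\to\infty$. The constants may depend on $\phi$ and $\varepsilon$.*

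The last two theorems take $D=1$. They show that neither relaxation in Theorem 2 can be dropped.

**Theorem 3.** *Let $n\ge k^3$. For every nonnegative measure $\hat\mu$ of mass $k$ computed from $n$ samples, there are a 1-Lipschitz $\phi$ and $P\in\mathcal M_k$ with*
$$\mathbb E\Big|\int\phi\,d\hat\mu-\theta(P;\phi)\Big|\gtrsim\sqrt{k/n}.$$

The histogram of any estimated distribution is such a measure. So this is the lower bound of [17, Theorem 1] without its Assumption 1, as conjectured there. Together with Theorem 1 and Corollary 1(i), it gives the second row of Table 1.

**Theorem 4.** *Let $k$ be sufficiently large and $n\ge n_0(k)$. Suppose that a finite signed measure $\hat\mu$, computed from $n$ samples, has worst-case risk at most $\Lambda^2R^*(n,k;\phi)$ for every continuous $\phi$, where $\Lambda\ge1$. Then $\Lambda\gtrsim\ln\ln k$.*

## 4 Estimator and Upper Bound Analysis

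### 4.1 Construction

Let $B\ge22$ be a large integer depending on $D$. Put $n'=Bn$ and $C_2=2B$. Split the $2n'$ samples from each distribution into two halves. Let $N_i',N_i''\in\mathbb Z^D$ be the counts of symbol $i$ in the two halves.

For $x\in[0,1]^D$ let
$$g_x=T_{I_{L(x)}(x),\,L(x)}\,\phi .$$
This polynomial has degree at most $11L(x)\le n'/2$. For a polynomial $g$, let $\hat g(N)$ be obtained by replacing each power $y_a^j$ with $(N_a)_j/(n')_j$, where $(\cdot)_j$ is the falling factorial. Under binomial sampling, $\hat g$ is unbiased for $g$. The estimator is
$$\hat\theta=\sum_{i=1}^k\hat g_{x_i}(N_i''),\qquad x_i=N_i'/n'.\tag{5}$$

Expanding $g_{x_i}$ shows that $\hat\theta=\int\phi\,d\hat\mu$. For each $i$, the measure $\hat\mu$ puts weight $\hat\ell_j(N_i'')$ on node $z_j$ of the window at $x_i$. Neither the nodes nor the weights depend on $\phi$.

### 4.2 Bias and Variance

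**Proposition 1.** *The estimator (5) satisfies $\sup_P\mathbb E(\hat\theta-\theta(P;\phi))^2\lesssim\rho(n,k;\phi)^2$.*

The estimator is exact for affine $\phi$. We may therefore fix any $\rho>\rho(n,k;\phi)$, subtract a linear function, and assume that
$$E_d(\phi;x)<\rho\,e^{-d}\sqrt{K(x)}\qquad\text{for all }x\text{ and }1\le d\le L(x).\tag{6}$$
Although $g_x$ may have high degree, (6) forces it to grow in the complex domain at a rate that does not depend on the degree.

**Lemma 3.** *Under (6), the following hold for all $x$.*

*(a) $|\phi(y)-\phi(x)|\lesssim\rho K(x)^{-1/2}(1+Z(x,y))^2$ for all $y$.*

*(b) $|g_x(y)-\phi(y)|\lesssim\rho\,v(y)$ for $y\in I_{L(x)}(x)$.*

*(c) If $u\ge0$ and $z\in\mathbb C^D$ satisfy $|z_a-x_a|\le\frac u{\sqrt n}\big(\sigma(x_a)+\frac u{\sqrt n}\big)$ for all $a$, then*
$$|g_x(z)-\phi(x)|\lesssim\rho K(x)^{-1/2}e^{Cu^2}.$$

**Lemma 4.** *Under (6), if $B$ is large enough, the $i$th summand $Y_i$ of (5) satisfies*
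$$|\mathbb EY_i-\phi(p_i)|\lesssim\rho\,v(p_i),\qquad\operatorname{Var}Y_i\lesssim\rho^2v(p_i).$$

*Proof of Proposition 1.* Since $\sum_iv(p_i)=1+D$, Lemma 4 bounds the bias by $C\rho$. Lemmas 2 and 4 bound the variance by $C\rho^2$. Let $\rho$ decrease to $\rho(n,k;\phi)$. ∎

## 5 Lower Bound Analysis

### 5.1 Lower Bound for Every $\phi$

**Proposition 2.** *If the integer $C_1$ is large enough in terms of $D$, then $\rho(C_1n,k;\phi)^2\lesssim R^*(n,k;\phi)$.*

Fix any $r>\sqrt{R^*(n,k;\phi)}$. Subtracting an affine function changes neither $R^*$ nor $\rho$. So assume $\phi(0)=\phi(e_1)=\dots=\phi(e_D)=0$, where the $e_a$ are the unit vectors.

The constraint $\sum_ip_i=\mathbf 1$ prevents us from moving one symbol alone. The first lemma shows that single values of $\phi$ are nevertheless controlled.

**Lemma 5.** *For all $x,y$, we have $|\phi(x)-\phi(y)|\lesssim r\,(1+Z(x,y))$.*

This lets one symbol absorb the fluctuations of a product prior. Put $n_*=400Dn$. For a signed measure $\tau$ on $[0,1]^D$, let $\Pi\tau$ be the $\tau$-mixture of the laws $\bigotimes_a\operatorname{Poi}(n_*x_a)$ on $\mathbb Z_+^D$.

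**Lemma 6.** *There is $c_0>0$, depending only on $D$, with the following property. Let $\nu$ be a finitely supported probability measure. Let $\tau$ have total mass zero and satisfy $|\tau|\le\nu$. Put $\chi=\sum_y\Pi\tau(y)^2/\Pi\nu(y)$. Let $1\le M\le k-2$ be an integer and $0<t\le1$. Suppose each of*
$$M\!\int|x|\,d\nu,\qquad nM\sum_a\operatorname{Var}_\nu(x_a),\qquad nM^2t^2\Big\|\int x\,d\tau\Big\|^2,\qquad Mt^2\chi$$
*is at most $c_0$. Then*
$$Mt\,\Big|\int\phi\,d\tau\Big|\le Cr+15\sqrt{M\operatorname{Var}_\nu\phi}.$$

Applying this to two-point priors sharpens Lemma 5.

**Lemma 7.** *For all $x,y$, with $w=v(x)+v(y)$, we have $|\phi(x)-\phi(y)|\lesssim r\,(w+Z(x,y)\sqrt w)$.*

The last ingredient is a moment matching bound of the kind used in [5, 7].

**Lemma 8.** *Let $\tau$ be supported on a nondegenerate box of $\angle$-diameter at most $h$. If $\tau$ annihilates all polynomials of total degree less than $m$, then*
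$$\|\Pi\tau\|_1^2\le\|\tau\|_1^2\sum_{j\ge m}\frac{(4Dn_*h^2)^j}{j!}.$$

*Proof of Proposition 2.* In this proof $I_d$, $K$, $L$ and $E_d$ are taken with $C_1n$ in place of $n$. We keep $Z=\sqrt n\,\angle$, which only weakens (4). Fix $x$ and $d\le L(x)$, and write $I=I_d(x)$ and $K=K(x)$. By (2), $K(y)\lesssim dK$ on $I$. It suffices to find $g$ of degree less than $d$ with
$$|\phi(y)-g(y)|\lesssim r\,e^{-d}\sqrt K\,v(y)\qquad(y\in I).\tag{7}$$

*Case $d\le22$.* Let $g$ be the constant $\phi(y_0)$, where $y_0$ is the lower corner of $I$. Then $v(y_0)\le v(y)$, and (2) gives
$$Z(y_0,y)^2\lesssim1\wedge n|y|\lesssim v(y)K.$$
Lemma 7 now gives (7).

*Case $d\ge23$.* Let $m=\lfloor(d-1)/11\rfloor\ge d/22$ and $g=T_{I,m}\phi$. Fix $y\in I$ and write $v=v(y)$. Define
$$\tau=\frac1W\Big(\delta_y-\sum_j\ell_j(y)\delta_{z_j}\Big),\qquad\nu=\frac1W\Big(\delta_y+\sum_j|\ell_j(y)|\delta_{z_j}\Big),$$
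where $W$ makes $\nu$ a probability measure. By Lemma 1, $W\lesssim1$ and $\tau$ annihilates all polynomials of degree at most $m$. Also $\phi(y)-g(y)=W\int\phi\,d\tau$. Combining (4) with (3) and Lemma 7 gives
$$\int|z|\,d\nu\lesssim v,\qquad\sum_a\operatorname{Var}_\nu(z_a)\lesssim\frac vn,\qquad\operatorname{Var}_\nu\phi\lesssim r^2v.\tag{8}$$

We next bound $\chi$. Since $|\Pi\tau|\le\Pi\nu$, we have $\chi\le\|\Pi\tau\|_1$. Apply Lemma 8 with $h=2\sqrt{d/(C_1n)}$. Using $j!\ge(j/e)^j$ and $m\ge d/22$, the series there is $\lesssim e^{-6d}$ once $C_1$ is large. Hence $\|\Pi\tau\|_1\lesssim e^{-3d}$.

Moreover, $\Pi\tau$ has total mass zero, so
$$\|\Pi\tau\|_1\le2\sum_a\sum_{u\in\mathbb Z_+^D}u_a|\Pi\tau(u)|=2\sum_a\|\Pi(n_*z_a\tau)\|_1\lesssim nv\,e^{-3d}.$$
The last step applies Lemma 8 to the measure $z_a\tau(dz)$, which annihilates total degree less than $m$ and has norm $\lesssim v$. Therefore
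$$\frac\chi v\lesssim\Big(\frac1v\wedge n\Big)e^{-3d}\le K(y)e^{-3d}\lesssim Ke^{-2d}.\tag{9}$$

Take $M=\lfloor c/v\rfloor$ and $t=c\,e^d/\sqrt K$, with $c>0$ a small constant. Since $e^d\le e\sqrt K$, we have $t\le1$.

If $M=0$, then $v\gtrsim1$. In this case $|\int\phi\,d\tau|\le\sqrt{\operatorname{Var}_\nu\phi}\lesssim rv$, which implies (7).

If $M\ge1$, then $M\asymp1/v$, and $M\le ck$ gives $M\le k-2$. The hypotheses of Lemma 6 follow from (8), (9) and $\int z\,d\tau=0$. Its conclusion is $Mt\,|\int\phi\,d\tau|\lesssim r$, which is (7). ∎

*Proof of Theorems 1 and 2.* Propositions 1 and 2 give Theorem 1. For Theorem 2, construct (5) with $C_1n$ in place of $n$, and combine the two propositions. ∎

### 5.2 Nonnegative Histograms

As in [17], the test function will depend on the hard instance. We give each probability three possible values. The likelihood of the middle value is then dominated by those of the outer two.

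*Proof of Theorem 3.* Put
$$J=\lfloor k/2\rfloor,\qquad c_j=\frac{J+j}{8J^2},\qquad c_j'=\frac1J-c_j,\qquad h=\frac1{32\sqrt{Jn}}.$$
For $\epsilon$ uniform on $\{-1,0,1\}^J$, let $P_\epsilon$ have the masses $c_j+\epsilon_jh$ and $c_j'-\epsilon_jh$, $j\le J$.

Since $n\ge k^3$, the tents $f_j(p)=(h-|p-c_j|)_+$ have disjoint supports. Also $\theta(P_\epsilon;f_j)=h\,1\{\epsilon_j=0\}$. Put $Y_j=\int f_j\,d\hat\mu\in[0,kh]$.

Fix all coordinates of $\epsilon$ except the $j$th, and let $\mathcal L_-,\mathcal L_0,\mathcal L_+$ be the three likelihoods. If $N_j,N_j'$ are the counts of the $j$th pair of symbols, then
$$\frac{\mathcal L_0^2}{\mathcal L_-\mathcal L_+}=\Big(1-\frac{h^2}{c_j^2}\Big)^{-N_j}\Big(1-\frac{h^2}{c_j'^2}\Big)^{-N_j'}.$$
Both $h^2/c_j^2$ and $h^2/c_j'^2$ are at most $J/(16n)$. So on the event $N_j+N_j'\le2n/J$ the ratio is at most $e^{1/4}$, and hence $\mathcal L_0\le\mathcal L_-+\mathcal L_+$. The complementary event has probability at most $e^{-n/(3J)}\le1/(2k)$. Since $0\le Y_j\le kh$,
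$$\mathbb E[Y_j;\epsilon_j=0]\le\mathbb E[Y_j;\epsilon_j\ne0]+h/6 .$$

The function $\phi_\epsilon=\sum_{\epsilon_j=0}f_j-\sum_{\epsilon_j\neq0}f_j$ is 1-Lipschitz. Averaging over $\epsilon$ gives $\mathbb E\,\theta(P_\epsilon;\phi_\epsilon)=Jh/3$ and $\mathbb E\int\phi_\epsilon\,d\hat\mu\le Jh/6$. Some $\epsilon$ therefore has expected error at least $Jh/6\gtrsim\sqrt{k/n}$. ∎

### 5.3 Equal Sample Sizes

Without extra samples, an optimal estimator must keep the frequencies below $\sqrt{\ln k}$ and discard those just above. We show that this sharp cutoff costs a logarithm, as with the classical Lebesgue constants.

*Proof of Theorem 4.* Put $J=k-1$, $W=k^3$ and $\beta=\sqrt{\ln k}$. For $j\le J$ let
$$c_j=\frac{J+j}{4J^2},\qquad s_j=\sqrt{c_j(1-c_j)/n},$$
and let $c_k=1-\sum_{j\le J}c_j\ge1/2$. Draw $x_1,\dots,x_J$ independently and uniformly from $[-W,W]$. Let $P_x$ have masses $c_j+s_jx_j$, with the remaining mass on symbol $k$.

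Let $\kappa$ equal 1 on $[-W,W]$, vanish outside $[-2W,2W]$, and be linear in between. For $0\le\xi\le2\beta$ define
$$f_{j,\xi}(c_j+s_ju)=\kappa(u)e^{i\xi u}.$$
For large $n$ these functions have disjoint supports in $j$, and $\theta(P_x;f_{j,\xi})=e^{i\xi x_j}$. We treat complex functions through their real and imaginary parts. Set
$$Y_j(\xi)=\int f_{j,\xi}\,d\hat\mu,\qquad m(\xi)=\frac1J\sum_j\mathbb E\big[e^{-i\xi x_j}Y_j(\xi)\big],$$
where the expectation includes $x$. We will use the trivial bound $R^*\le k^2\sup|\phi|^2$.

*Step 1: low frequencies.* Let $\phi=\sum_jz_jf_{j,\xi}$ with $|z_j|=1$, and consider the estimator $e^{\xi^2/2}\sum_i\phi(N_i/n)$, where $N_i$ is the count of symbol $i$. By Lemma 2 its variance is $\lesssim ke^{\xi^2}$.

Its bias per symbol is at most $e^{\xi^2/2}(1/W+o(1))$ as $n\to\infty$, uniformly in $p$, $z$ and $\xi$. Indeed, if $(p-c_j)/s_j$ stays bounded for some $j$, this follows from the central limit theorem, because $\kappa$ is $(1/W)$-Lipschitz. If it diverges for every $j$, it follows from Chebyshev's inequality.

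Hence $R^*(n,k;\phi)\lesssim ke^{\xi^2}$ for large $n$. For each $x$, choose $z_j=e^{-i\xi x_j}$, and then average over $x$. This gives
$$|m(\xi)-1|\lesssim\Lambda e^{\xi^2/2}/\sqrt k.\tag{10}$$

*Step 2: high frequencies.* Choose the $z_j$ as independent random signs. The trivial bound gives $\sum_j\mathbb E|Y_j(\xi)|^2\lesssim\Lambda^2k^2$. By Cauchy–Schwarz,
$$|m(\xi)|\lesssim\Lambda\sqrt k\,\max_j\big\|\mathbb E[e^{-i\xi x_j}\mid\text{data},(x_l)_{l\ne j}]\big\|_2 .$$

Only symbols $j$ and $k$ contribute to the log-likelihood of $x_j=u$. By Taylor expansion, up to a term free of $u$, it equals $-F_j(u-U)^2/2+o_P(1)$ uniformly on $[-W,W]$. Here
$$F_j=(1-c_j)(1+c_j/c_k)=1+O(1/k),$$
and $U-x_j$ is asymptotically $\mathcal N(0,1/F_j)$.

The posterior of $x_j$ therefore approaches, in total variation, the law $\mathcal N(U,1/F_j)$ conditioned on $[-W,W]$. With probability $1-O(k^{-2})$ we have $|U|\le W-k$, and then the conditioning has an exponentially small effect. So for large $n$ the norm above is at most $e^{-\xi^2/(2F_j)}+O(1/k)$. Since $\xi^2\le4\ln k$,
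$$|m(\xi)|\lesssim\Lambda\big(\sqrt k\,e^{-\xi^2/2}+k^{-1/2}\big).\tag{11}$$

*Step 3: the cutoff.* Let $w(\xi)=1/(\beta-\xi)$ for $1/\beta\le|\xi-\beta|\le\beta$, and $w=0$ elsewhere. Boundedness of the sine integral gives $\sup_u|\int w(\xi)e^{i\xi u}d\xi|\lesssim1$. Thus
$$\phi_x=\sum_j\int w(\xi)e^{-i\xi x_j}f_{j,\xi}\,d\xi$$
is bounded by a constant, and $\theta(P_x;\phi_x)=J\int w=0$. The trivial bound gives $|\int wm|\lesssim\Lambda$.

On the other hand, for $1/\beta\le t\le\beta$, (10) and (11) give
$$|m(\beta-t)-m(\beta+t)-1|\lesssim\Lambda\big(e^{-\beta t/2}+k^{-1/2}\big).$$
Integrating against $dt/t$ yields $|\int wm-\ln\beta^2|\lesssim\Lambda$. Hence $\ln\ln k=\ln\beta^2\lesssim\Lambda$. ∎

## 6 Discussion

Local polynomial approximation describes the difficulty of every bounded additive functional, and one linear form of the polynomial method is sample-optimal for all of them. The obstacle to universal estimation at high accuracy is positivity of the estimated histogram.

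Our comparisons allow a constant factor in the sample size, which we have not optimized. For very smooth $\phi$, such a factor can change the risk by more than a constant. We have not determined whether $(1+\varepsilon)n$ samples suffice in Theorem 2, or whether the bound in Theorem 4 is attained. Unequal sample sizes and unbounded functionals, such as the Kullback–Leibler divergence, are also not covered.

## A Proof of Lemma 1

Consider first one side $[a,b]$ of the box. Let $f$ be a trigonometric polynomial of degree at most $m$. For fixed $t$, the function $u\mapsto f(u)\mathcal D_m(t-u)^5$ has degree at most $6m$. It is therefore reproduced by interpolation with the kernel $\mathcal D_{6m}$ at the points $t_j$, $|j|\le6m$. Evaluating at $u=t$ gives
$$f(t)=\sum_{|j|\le6m}f(t_j)\ell(t-t_j).$$
Taking $f$ even, and then tensor products, proves the first claim.

Write $a=\sin^2\alpha$, $b=\sin^2\alpha'$ and $y=y(t)$ with $t\in[0,\pi]$. Then
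$$\frac d{dt}\arcsin\sqrt y=\frac12\sqrt{\frac{(y-a)(b-y)}{y(1-y)}}\le\frac{b-a}{2\sqrt{b(1-a)}}=\frac{\sin(\alpha'-\alpha)\sin(\alpha'+\alpha)}{2\sin\alpha'\cos\alpha}\le\alpha'-\alpha .$$
Since $\alpha'-\alpha\le2\sqrt{d/n}$, it follows that $1+dZ(z_j,y)^2\lesssim w_j^2$, where $w_j=1+m|t-t_j|$.

For $|u|\le\pi$ and $i\le2$ we have $|\mathcal D_m^{(i)}(u)|\lesssim m^i/(1+m|u|)$. Hence $|\ell^{(i)}(u)|\lesssim m^i(1+m|u|)^{-6}$, and $|\ell_j(y)|\lesssim w_j^{-6}$. Since $\sum_jw_j^{-2}\lesssim1$, we get $\sum_j|\ell_j(y)|w_j^2\lesssim1$.

We next show that $\sum_j|\ell_j(y)|(z_j-a)w_j^2\lesssim y-a$. Note that $z_j-a\asymp(b-a)t_j^2$ and $y-a\asymp(b-a)t^2$.

- If $mt\ge1$, then $t_j\le tw_j$, and the claim follows.
- If $mt<1$, the term $j=0$ vanishes. For $j\ge1$, the function $\ell_j(y(t))$ is even in $t$ and vanishes at $t=0$. So $|\ell_j(y)|\lesssim(mt)^2w_j^{-6}$. Since $t_j\lesssim w_j/m$, the claim follows again.

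Adding the two estimates gives $\sum_j|\ell_j(y)|z_jw_j^2\lesssim y$. On the box, $1+dZ^2$ is bounded by a constant times the product of the one-dimensional weights $w_j^2$. Multiplying the one-dimensional bounds, separately for each summand of $v(z_j)+v(y)$, proves (4). ∎

## B Proof of Lemma 2

Let $\xi_{ti}$ be the standardized indicator of $\{X_t=i\}$, taken to be zero if the indicator is degenerate. Let $\Gamma_t$ be the covariance matrix of $(\xi_{ti})_i$, and let $q$ be the law of $X_t$. For all real $a_i$,
$$\operatorname{Var}\sum_ia_i1\{X_t=i\}=\sum_{i<j}q_iq_j(a_i-a_j)^2\le2\sum_ia_i^2q_i(1-q_i).$$
So $0\preceq\Gamma_t\preceq2I$, and its diagonal entries are at most one. By the Schur product theorem, every entrywise product of these matrices is also $\preceq2I$.

Expand $U_i-\mathbb EU_i=\sum_{A\ne\emptyset}c_{iA}\prod_{t\in A}\xi_{ti}$, with zero coefficients on vanishing products. Terms with different $A$ are orthogonal. The terms with a given $A$ contribute at most $2\sum_ic_{iA}^2$ to the variance of the sum. Finally, $\sum_Ac_{iA}^2=\operatorname{Var}U_i$. ∎

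## C Proof of Lemma 3

(a) By (6) with $d=1$ and (2), the oscillation of $\phi$ on $I_1(z)$ is $\lesssim\rho K(z)^{-1/2}$ for every $z$. Join $x$ to $y$ by $\lceil Z(x,y)\rceil$ equal steps in the coordinates $\arcsin\sqrt{x_a}$, and use (2) at each step.

(b) Write $K=K(x)$ and $L=L(x)$. For $d\le L$, choose $f_d$ of degree less than $d$ with
$$|\phi-f_d|\le\rho e^{-d}\sqrt K\,v\quad\text{on }I_d(x).$$
By Lemma 1, $g_x-f_L=T(\phi-f_L)$, where $T$ is the operator defining $g_x$. This is $\lesssim\rho e^{-L}\sqrt K\,v\le\rho v$ in absolute value on $I_L(x)$, which proves (b).

(c) Put $f_{L+1}=g_x$. For $d\le L$, the polynomial $f_{d+1}-f_d$ has degree at most $11d$. Since $v\lesssim d/K$ on $I_d(x)$, it is $\lesssim\rho K^{-1/2}de^{-d}$ in absolute value there.

Bernstein's growth inequality [18] says that a polynomial of degree $m$ bounded by 1 on $[-1,1]$ is bounded by $R^m$ on the ellipse $|z-1|+|z+1|=R+1/R$. Points of this ellipse are at distance at least $\cosh(\ln R)-1\ge(\ln R)^2/2$ from $[-1,1]$. Hence, for any interval $I$ and any polynomial $f$ of degree $m$,
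$$|f(z)|\le\sup_I|f|\cdot\exp\Big(2m\sqrt{\operatorname{dist}(z,I)/|I|}\Big).$$

For the point $z$ in (c) and each side of $I_d(x)$, the ratio under the square root is $\lesssim u/\sqrt d+u^2/d$. Applying the inequality in each coordinate costs a factor
$$\exp\big(C(d^{3/4}u^{1/2}+d^{1/2}u)\big)\le\exp(d/2+C'u^2),$$
by Young's inequality. Summing over $d$ gives $|g_x(z)-f_1|\lesssim\rho K^{-1/2}e^{C'u^2}$. The constant $f_1$ is within $C\rho K^{-1/2}$ of $\phi(x)$. ∎

## D Proof of Lemma 4

Write $p=p_i$, $x=x_i$ and $Z=Z(x,p)$. The constants in the exponents below do not depend on $B$.

For Bernoulli laws at angular distance $\angle$, the Kullback–Leibler divergence is at least $-2\ln\cos\angle\ge\angle^2$. So Chernoff's bound gives $\mathbb P(Z\ge t)\le2De^{-Bt^2}$. For large $B$ we obtain
$$\mathbb Ee^{CZ^2}\lesssim1,\qquad\mathbb E[e^{CZ^2};Z\ge1]\lesssim1\wedge n|p|.\tag{12}$$
The second bound needs an argument only when $n|p|$ is below a small constant. In that case $Z\ge1$ forces $N_i'\neq0$, and $Z^2\lesssim1+|N_i'|$. It remains to use $\mathbb E[e^{C|N_i'|}-1]\lesssim n|p|$.

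*Conditional mean.* Given $x$, the mean of $Y_i$ is $g_x(p)$. Put $\eta=|g_x(p)-\phi(p)|$.

If $Z^2\le L(x)$, then $\eta\lesssim\rho v(p)$ by Lemma 3(b). Otherwise $Z\ge1$ and $K(x)^{1/2}\le e^{Z^2}$. Lemma 3(a), Lemma 3(c) with $u=2Z$, and (2) then give
$$\eta\lesssim\rho K(x)^{-1/2}e^{CZ^2}\lesssim\rho K(p)^{-1}e^{C'Z^2}.$$
By (12) and (2), $\mathbb E\eta\lesssim\rho v(p)$ and $\mathbb E\eta^2\lesssim\rho^2v(p)$.

*Conditional variance.* The Hoeffding decomposition of the U-statistic $\hat g_x$ gives, with multi-indices $j$,
$$\operatorname{Var}(Y_i\mid x)=\sum_{j\ne0}\frac{(\partial^jg_x(p))^2}{j!}\prod_a\frac{\sigma(p_a)^{2j_a}}{(n')_{j_a}} .$$
Only $j_a\le n'/2$ occurs, so $(n')_{j_a}\ge(n'/2)^{j_a}$. Put $s_a^2=2(\sigma(p_a)^2+1/n)/n'$. For $j\ne0$ the product is at most $(1\wedge n|p|)\prod_as_a^{2j_a}$.

Let $\zeta$ be a standard complex Gaussian vector, and put $z_a=p_a+s_a\zeta_a$. The monomials $\zeta^j$ are orthogonal with squared norms $j!$. Therefore
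$$\operatorname{Var}(Y_i\mid x)\le(1\wedge n|p|)\;\mathbb E_\zeta|g_x(z)-\phi(x)|^2 .$$
By (1), Lemma 3(c) applies to $z$ with $u=C(1+Z+\|\zeta\|/\sqrt B)$. For large $B$ we have $\mathbb Ee^{C\|\zeta\|^2/B}\lesssim1$. Using (2) and (12),
$$\mathbb E\operatorname{Var}(Y_i\mid x)\lesssim\rho^2\,\frac{1\wedge n|p|}{K(p)}\lesssim\rho^2v(p).$$
The lemma follows from $\operatorname{Var}Y_i\le\mathbb E\eta^2+\mathbb E\operatorname{Var}(Y_i\mid x)$. ∎

## E Proof of Lemma 5

Let $H(P,P')^2=\sum_{i,a}(\sqrt{p_{ia}}-\sqrt{p'_{ia}})^2$. Le Cam's two-point method gives $|\theta(P;\phi)-\theta(P';\phi)|\lesssim r$ when $nH^2\le1$. Subdividing the geodesic between $\sqrt P$ and $\sqrt{P'}$ gives, in general,
$$|\theta(P;\phi)-\theta(P';\phi)|\lesssim r\,\big(1+\sqrt n\,H(P,P')\big).\tag{13}$$
We use this for tuples with at most three nonzero entries.

*A uniform bound.* This step is a stability argument in the manner of [19]. For $x+y\le\mathbf 1$, compare $(x,y,\mathbf 1-x-y)$ with $(x+y,0,\mathbf 1-x-y)$. This gives
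$$|\phi(x+y)-\phi(x)-\phi(y)|\lesssim r\sqrt n.\tag{14}$$
Let $S=\sup_t|\phi(te_a)|$, which is finite. For $t\le1/2$, (14) gives $|\phi(te_a)|\le S/2+Cr\sqrt n$. The same holds for $t>1/2$, by (14) and $\phi(e_a)=0$. So $S\lesssim r\sqrt n$. Applying (14) once for each coordinate gives $\sup|\phi|\lesssim r\sqrt n$.

By subdividing the path from $x$ to $y$, it now suffices to prove $|\phi(x)-\phi(y)|\lesssim r$ when $Z(x,y)\le1/20$.

*Small coordinates.* Suppose all $x_a\le1/2$. Put $J=\lceil\sqrt n\rceil$ and $z_l=\mathbf 1/4+l(x-y)$ for $0\le l\le J$. These points lie in $[0.15,0.35]^D$. The tuples $(x,z_l,\mathbf 1-x-z_l)$ and $(y,z_{l+1},\mathbf 1-x-z_l)$ are at distance $H\lesssim n^{-1/2}$. So (13) gives
$$|\phi(x)-\phi(y)-\phi(z_{l+1})+\phi(z_l)|\lesssim r .$$
Averaging over $l<J$ and using the uniform bound proves the claim.

*General coordinates.* Let $A=\{a:x_a>1/2\}$. Write $u_A$ for a vector $u$ with its coordinates outside $A$ set to zero. Define
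$$P_1(u)=\big(u,\ (\mathbf 1-u)_A,\ (\mathbf 1-u)_{A^c}\big),\qquad P_2(u)=\big(\mathbf 1_A,\ u_{A^c},\ (\mathbf 1-u)_{A^c}\big).$$
Each tuple moves by $H\lesssim n^{-1/2}$ as $u$ changes from $x$ to $y$. By (13), the quantity
$$\theta(P_1(u);\phi)-\theta(P_2(u);\phi)=\phi(u)+\phi((\mathbf 1-u)_A)-\phi(u_{A^c})-\phi(\mathbf 1_A)$$
changes by $O(r)$. The second and third terms change by $O(r)$, by the previous case. Hence so does $\phi(u)$. ∎

## F Proof of Lemma 6

For each sign, draw $x_1,\dots,x_M$ independently from $\nu_\pm=\nu\pm t\tau\le2\nu$. Put $S=\sum_ix_i$ and $s=M\int x\,d\nu$. Then $\mathbb E|S|\le2c_0$ and $n\,\mathbb E\|S-s\|^2\le3c_0$. So the event
$$\mathcal E=\{|S|\le1/2,\ \|S-s\|\le n^{-1/2}\}$$
has probability at least $1-7c_0$. On $\mathcal E$ let
$$P=\big(x_1,\dots,x_M,\ \tfrac14\mathbf 1,\ \tfrac34\mathbf 1-S,\ 0,\dots,0\big),$$
and otherwise let $P$ be arbitrary.

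On $\mathcal E$, the coordinates of $\frac34\mathbf 1-S$ lie in $[1/4,3/4]$. Lemma 5 therefore gives $|\phi(\frac34\mathbf 1-S)-\phi(\frac34\mathbf 1-s)|\lesssim r$. By Chebyshev's inequality, with probability at least $0.99-7c_0$, the value $\theta(P;\phi)$ is within $Cr+10\sqrt{2M\operatorname{Var}_\nu\phi}$ of $A+M\int\phi\,d\nu_\pm$. Here $A$ does not depend on the sign.

Draw $\operatorname{Poi}(n_*)$ samples from each distribution. With probability at least $0.99$, all $D$ samples have size at least $n$. An estimator of risk at most $r^2$, applied to the first $n$ points of each, is then within $10r$ of $\theta(P;\phi)$ with probability at least $0.99$. For small $c_0$, the estimate thus falls with probability at least $0.9$ in an interval with center $A+M\int\phi\,d\nu_\pm$ and radius $C'r+10\sqrt{2M\operatorname{Var}_\nu\phi}$.

We now compare the two laws of the counts. Let $Q_\pm$ be the law under which the first $M$ count vectors are independent with law $\Pi\nu_\pm$, and the remaining counts are independent Poisson variables with means $n_*\mathbf 1/4$, $n_*(\frac34\mathbf 1-s)$ and $0$.

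Poisson vectors with means $\lambda,\lambda'$ have squared Hellinger distance at most $\|\sqrt\lambda-\sqrt{\lambda'}\|^2$. So the actual law is within $7c_0+C\sqrt{c_0}$ of $Q_\pm$ in total variation. The squared Hellinger distance between $Q_+$ and $Q_-$ is at most
$$M\sum_y\frac{(2t\,\Pi\tau(y))^2}{2\,\Pi\nu(y)}=2Mt^2\chi\le2c_0 .$$
For small $c_0$, the two actual laws are therefore within $1/2$ in total variation. The two intervals must then intersect. Their centers differ by $2Mt|\int\phi\,d\tau|$, which proves the lemma. ∎

## G Proof of Lemma 7

Write $Z=Z(x,y)$ and $\Delta=|\phi(x)-\phi(y)|$. Let $c>0$ be a small constant, and first suppose $0<Z\le c/30$. Put $M=\lfloor c/w\rfloor$.

If $M<900$, then $w\gtrsim1$, and Lemma 5 suffices. Otherwise take
$$\nu=\frac{\delta_x+\delta_y}2,\qquad\tau=\frac{\delta_x-\delta_y}2,\qquad t=1\wedge\frac c{Z\sqrt M}.$$
Here $\chi$ is at most the squared Hellinger distance between $\Pi\delta_x$ and $\Pi\delta_y$, so $\chi\lesssim Z^2$. Together with (3), this verifies the hypotheses of Lemma 6. Hence
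$$Mt\Delta/2\le Cr+15\sqrt M\,\Delta/2.$$
Since $Mt\ge30\sqrt M$, we obtain $\Delta\lesssim r/(Mt)\lesssim r(w+Z\sqrt w)$.

If $Z>c/30$, join $x$ to $y$ by $O(Z)$ steps of the previous kind, along a segment in angular coordinates. Every intermediate point $z$ has $v(z)\le w$. So each step contributes $O(r\sqrt w)$. ∎

## H Proof of Lemma 8

Let $b$ be the upper corner of the box. Summing the Poisson series gives
$$\sum_u\frac{\Pi\tau(u)^2}{\Pi\delta_b(u)}=\iint\exp\Big(n_*\sum_a\frac{(x_a-b_a)(x_a'-b_a)}{b_a}\Big)\,\tau(dx)\,\tau(dx').$$
Since $x_a\le b_a$, (1) gives $(x_a-b_a)^2/b_a\le4h^2$. So the exponent is at most $4Dn_*h^2$ in absolute value. In the power series of the exponential, the terms of order less than $m$ integrate to zero. By Cauchy–Schwarz, the left side is at least $\|\Pi\tau\|_1^2$. ∎

## I Proof of Corollary 1

(i) Use the approximants $g$ from the proof of Proposition 2, with windows at sample size $n$. By (3), (4) and Cauchy–Schwarz,
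$$|\phi(y)-g(y)|\lesssim\sqrt{v(y)/(nd)}\quad\text{on }I_d(x).$$
Put $\kappa=k\wedge n$.

If $d\ge(\ln\kappa)/4$, use $e^d\le e\sqrt{K(x)}$ and $v\ge1/k$. The corresponding term of $\rho$ is $\lesssim\sqrt{k/(n\ln\kappa)}$.

If $d<(\ln\kappa)/4$, use $1/v(y)\le(k/\kappa)K(y)\lesssim(k/\kappa)\,dK(x)$. The term is then $\lesssim e^d\sqrt{k/(\kappa n)}\le\kappa^{-1/4}\sqrt{k/n}$, which is small enough.

(ii) Constants here may depend on $\phi$. Approximate $\phi$ uniformly on $\{|x|=1\}$ by a Lipschitz function, and extend it homogeneously. This gives a Lipschitz $\phi_1$ with $|\phi-\phi_1|\le\varepsilon|x|/(2D)$. The two functionals differ by at most $\varepsilon/2$. Part (i) and Theorem 1 give the upper bound.

For the lower bound, take $n=\lfloor ck/\ln k\rfloor$ with $c$ small, and form windows at sample size $C_1n$. Put $d=L(0)\asymp\ln k$ and $m=C_1nd\le k$. By Theorem 1, it suffices to bound $E_d(\phi;0)$ below by a positive constant.

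Suppose $E_d(\phi;0)<\eta\le1$. Rescaling by $m$ and using homogeneity, we obtain a polynomial $G$ of degree less than $d$ with
$$|G(z)-\phi(z)|\le\eta(1+|z|)\quad\text{on }[0,X]^D,\qquad X\asymp d^2.$$
The polynomial
$$s(t)=\frac{X}{2d^2t}\Big(1-\cos\big(d\arccos(1-2t/X)\big)\Big)$$
satisfies $s(0)=1$ and $0\le s(t)\lesssim1/(1+t)$ on $[0,X]$. Thus $s$ and $G(z)\prod_as(z_a)$ are bounded and have degree $O(d)$.

Markov's inequality [18] bounds the derivative of a degree-$j$ polynomial on $[0,X]$ by $2j^2/X$ times its supremum. So both polynomials have bounded first and second derivatives. Consequently $s\ge1/2$ on a fixed interval $[0,t_0]$, and $G$ has bounded second derivatives on $[0,t_0]^D$.

Since $\phi$ is continuous and not linear, there are $z,z'$ with $\gamma=\phi(z+z')-\phi(z)-\phi(z')\ne0$. Comparing this with the second difference of $G$ at $0$, $tz$, $tz'$ and $t(z+z')$ gives $t|\gamma|\lesssim t^2+\eta$ for small $t$. A sufficiently small fixed $t$ yields $\eta\gtrsim1$. ∎
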